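# Tamed to compatible: Cohomology classes and volume forms

Claude

*Autonomous unpublished manuscript*

ABSTRACT: A tamed almost complex structure on a closed 4-manifold is now known to be compatible with a symplectic form. This article studies the classes and the volume forms of the compatible forms, with no assumption on Betti numbers or genericity. The cone of taming classes and the cone of compatible classes are dual to each other once the curves of negative self-intersection are taken into account. Every volume form is an $L^1$ limit of volume forms of compatible symplectic forms, and the class can be fixed in advance precisely when $h^- = b^{2+}-1$.

## 1. Introduction

Fix a closed, connected 4-manifold $X$ with a smooth almost complex structure $J$, and orient $X$ by $J$. A symplectic form $\omega$ *tames* $J$ if $\omega(v,Jv)>0$ for all $v\neq0$. It is *compatible* with $J$ if it is also $J$-invariant. Donaldson [D] asked whether a tamed $J$ always has a compatible symplectic form. Taubes [T1], [T2] proved this for generic $J$ when $b^{2+}=1$, and a recent preprint of OpenAI [O] proves it in general. This article takes up the next two questions: which classes contain compatible forms, and which volume forms can these forms have?

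**a) The results**

Let $\mathcal K^t,\mathcal K^c\subset H^2(X;\mathbb R)$ be the convex cones of classes of taming and of compatible symplectic forms. Let $H_J^+$ and $H_J^-$ be the spaces of classes of closed invariant and of closed anti-invariant 2-forms, and put $h^-=\dim H_J^-$. By [DLZ, Theorem 2.3], $H^2(X;\mathbb R)=H_J^+\oplus H_J^-$. This splitting is orthogonal for the cup product, which is positive definite on $H_J^-$.

The cone $\mathcal K^c$ is open in $H_J^+$. The cone $\mathcal K^t$ is open, is invariant under translation by $H_J^-$, and consists of classes of positive square. Thus $h^-\le b^{2+}-1$ when $J$ is tamed, with equality if $b^{2+}=1$.

A *curve* is an irreducible, compact $J$-holomorphic subvariety $C$, possibly singular. Its Poincaré dual is $e_C$, and $C$ is *negative* if $e_C\cdot e_C<0$. Volume forms are smooth and positive.

**Theorem 1**: *Suppose that $J$ is tamed by a symplectic form.*

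- *A class $a\in H_J^+$ is in $\mathcal K^c$ if and only if $a\cdot e_C>0$ for every negative curve $C$ and $a\cdot b>0$ for every non-zero $b\in\overline{\mathcal K^t}\cap H_J^+$.*
- *A class $a\in H^2(X;\mathbb R)$ is in $\mathcal K^t$ if and only if $a\cdot e_C>0$ for every negative curve $C$ and $a\cdot b>0$ for every non-zero $b\in\overline{\mathcal K^c}$.*
- *Given a volume form $\sigma$ and $\varepsilon>0$, there is a compatible symplectic form $\Omega$ with $\Omega\wedge\Omega>\sigma$ at every point and $\int_X(\Omega\wedge\Omega-\sigma)<\varepsilon$.*

The next theorem says exactly when the class and the volume form can be chosen independently. Its first bullet covers every tamed $J$ when $b^{2+}=1$.

**Theorem 2**: *Suppose that $J$ is tamed by a symplectic form $\omega$.*

- *Assume $h^-=b^{2+}-1$, and let $\sigma$ be a volume form. A class $a\in H_J^+$ contains a compatible form $\Omega$ with $\Omega\wedge\Omega>\sigma$ everywhere if and only if*
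$$a\cdot a>\textstyle\int_X\sigma,\qquad a\cdot[\omega]>0,\qquad a\cdot e_C>0\ \text{ for every negative curve } C.$$
- *Assume $h^-<b^{2+}-1$. Then for every $a\in\mathcal K^c$ there is a volume form $\sigma$ with $\int_X\sigma<a\cdot a$ such that no compatible form $\Omega$ in $a$ obeys $\Omega\wedge\Omega>\sigma$ everywhere.*

The last theorem does not assume a taming form. Let $F$ be a positive invariant 2-form. Call a closed current $T$ a *taming current* if, for some $\varepsilon>0$, one has $T(\alpha)\ge\varepsilon\int_X\alpha\wedge F$ for all semi-positive invariant $\alpha$. Call it a *Kähler current* if it also annihilates the anti-invariant forms.

**Theorem 3**: *If $J$ has a taming current, then it has a compatible symplectic form. Moreover, a class is in $\mathcal K^t$ (respectively $\mathcal K^c$) if and only if it contains a taming (respectively Kähler) current and pairs positively with every negative curve.*

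In particular, the averaging method of [T1] and [T2] needs only the lower bound on the averaged current, and not the upper bound.

**b) Earlier work**

For integrable $J$, the description of the Kähler cone by curves is due to Buchdahl [B] and Lamari [La]; see also [DP]. The volume form is then prescribed by Yau's theorem. Li and Zhang [LZ] and Zhang [Z, Question 1.4] asked for an almost complex version of this Nakai–Moishezon criterion. They obtained it for certain rational and ruled surfaces, and for generic $J$ when $b^{2+}=1$.

Under the hypothesis $h^-=b^{2+}-1$, the existence of a compatible form is the main theorem of [TWZZ]. Under the same hypothesis, the Nakai–Moishezon criterion (the first bullet of Theorem 2 without $\sigma$) is stated in the preprint [WWZ, Theorem 5.1], which builds on [TWZZ]. According to [O], some local estimates in [TWZZ] have been questioned. Neither paper is used here.

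The closest work is [O]. Its revised version characterizes the compatible classes among the invariant taming classes by positivity on the closure of $\mathcal K^t\cap H_J^+$. The first bullet of Theorem 1 replaces the assumption that the class is taming by a condition on negative curves. The second bullet describes the taming cone itself.

Several ideas below come from [O]: smoothing by a resolvent, the kernel and commutator estimates, the bounds (4.6), and the use of the angular bound to split off the part of a current with positive density. The proofs are included because the currents here are more general. Two steps are new. The first shows that *every* function of the density gives a closed current, which identifies the part with positive density as a sum of curves. The second bounds the determinant of the remainder by its self-intersection number.

**c) What is not proved**

Theorems 1 and 2 stop short of a smooth solution of the Calabi–Yau equation $\Omega\wedge\Omega=\sigma$ considered in [D]. Proposition 7.1 gives a weak solution, whose regularity is not established here. The preprint [WZZZ] announces smooth solutions of a generalized Monge–Ampère equation on almost Kähler 4-manifolds; it is not used here. By the second bullet of Theorem 2, arbitrary volume forms cannot be prescribed within a fixed class unless $h^-=b^{2+}-1$.

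## 2. The argument for the theorems

The plan is as follows. If the desired form does not exist, the Hahn–Banach theorem gives a closed current that obstructs it. Proposition 2.1 writes this current as a sum of curves and a diffuse remainder. The hypotheses control the curves, and Proposition 2.2 controls the remainder.

**a) Notation**

Fix a $J$-invariant metric $g$, put $F=g(J\cdot,\cdot)$, and use $g$ to identify bivectors with 2-forms. The pointwise inner product is $\langle\,,\rangle$. The $L^2$ inner product and norm are $(\,,)$ and $\|\cdot\|$. Let $\Pi$ be the orthogonal projection onto the anti-invariant forms; these forms are self-dual. Throughout, $c$ is a constant that may depend on the currents at hand, but not on points of $X$ or on the small scale $r$.

Let $\mathcal L$ be the bundle of pairs $(x,\ell)$ with $\ell=v\wedge Jv$ and $v$ a unit vector at $x$. The self-dual part of $\ell$ is $\frac12F$. The anti-self-dual part $\ell^-$ ranges over the sphere $|\ell^-|^2=\frac12$. An invariant form $\alpha$ is positive (semi-positive) when $\alpha(\ell)>0$ ($\ge0$) for all $\ell$. Positive forms obey
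$$\alpha\wedge\beta\ \ge\ \big((\alpha\wedge\alpha)(\beta\wedge\beta)\big)^{1/2}.\tag{2.1}$$

A *current* is a continuous linear functional on smooth 2-forms. It is viewed as a distributional 2-form through the $L^2$ pairing. It is *closed* if it annihilates exact forms, and then its class is defined by $[T]\cdot[\alpha]=T(\alpha)$. Examples are $\Phi_\Omega(\alpha)=\int_X\alpha\wedge\Omega$ for a closed form $\Omega$, and $\Phi_C(\alpha)=\int_C\alpha$ for a curve $C$. Every current is written as
$$T=P+Q,\qquad Q=\Pi T.$$
If $T$ is closed and $Q=0$, then $[T]$ is orthogonal to $H_J^-$, so $[T]\in H^+_J$.

Let $\mathcal T$ be the set of closed currents such that $P$ is *positive*, that is, non-negative on semi-positive forms. Write $P\ge\varepsilon F$ if $P-\varepsilon\Phi_F$ is positive. Since $F(\ell)=1$, a positive $P$ extends to a positive functional on $C^0(\mathcal L)$. So there is a finite measure $\lambda$ on $\mathcal L$ with $P(\alpha)=\int\alpha(\ell)\,d\lambda$.

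Let $\mu$ be the push-forward of $\lambda$ to $X$. Then $P=p\mu$, where $p=\frac12F+p^-$ is the average of $\ell$ over the fiber. Set
$$q(p)=\langle p,*p\rangle=\tfrac12-|p^-|^2,\qquad \nu=q(p)^{1/2}\mu .$$
For example, $\nu=0$ for $\Phi_C$. For $\Phi_\Omega$ with $\Omega$ compatible and $\Omega\wedge\Omega=h^2\,d\mathrm{vol}$, one has $\nu=h\,d\mathrm{vol}$.

Call $T\in\mathcal T$ *diffuse* if $r^{-2}\mu(B_r(x))\to0$ as $r\to0$ for $\mu$-almost every $x$. Decorations on $T$ are inherited by $P,Q,\lambda,\mu,\nu$.

**b) Two propositions about currents**

**Proposition 2.1**: *If $T\in\mathcal T$, then $Q\in L^2$ and*
$$T=T^0+\sum\nolimits_i\theta_i\Phi_{C_i}.$$
*Here the $C_i$ are at most countably many curves, $\theta_i>0$, and $\sum_i\theta_i\,\mathrm{area}(C_i)<\infty$. The current $T^0\in\mathcal T$ is diffuse, with $Q^0=Q$ and $\nu^0=\nu$. If $P\ge\varepsilon F$, then $P^0\ge\varepsilon F$.*

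This is an analog of Siu's decomposition [Siu]. Versions for closed positive currents on almost complex manifolds appear in [E] and [TWZZ]. Here $P$ need not be closed.

**Proposition 2.2**: *Let $T,T'\in\mathcal T$.*

- *If at least one of them is diffuse and $P\ge\varepsilon F$ with $\varepsilon\ge0$, then $[T]\cdot[T']\ge(Q,Q')+\varepsilon\mu'(X)$.*
- *If $T$ is diffuse, then $\nu$ has an $L^2$ density and $\|\nu\|^2\le[T]\cdot[T]$.*

For intersections of curves with closed positive currents, compare [C]. Both propositions are proved in Sections 4–6. They imply, for every $T\in\mathcal T$ and every curve $C$, that
$$[T^0]\cdot e_C\ge0\qquad\text{and}\qquad \|\nu\|^2\le[T^0]\cdot[T^0]\le[T^0]\cdot[T].\tag{2.2}$$
Recall also that distinct curves meet in a finite set and have non-negative intersection number [M].

**c) Separation**

The next lemma follows the method of Sullivan [Su] and Harvey–Lawson [HL]. Let $h$ be a smooth function that is either positive or identically zero. Let $\mathcal U_h$ be the set of smooth positive invariant forms $\alpha$ with $\alpha\wedge\alpha>h^2d\mathrm{vol}$. This set is open in the space of invariant forms. By (2.1), it is convex and is preserved by adding semi-positive forms.

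**Lemma 2.3**:

- *If $a\notin\mathcal K^t$, there is a non-zero $T\in\mathcal T$ with $Q=0$ and $[T]\cdot a\le0$.*
- *Every positive $P$ obeys $\inf_{\mathcal U_h}P\le\int h\,d\nu$.*
- *Suppose that a non-empty convex set $\mathcal A\subset H_J^+$ contains no class of a closed form from $\mathcal U_h$. Then there is $T\in\mathcal T$ with $P\ne0$ and $[T]\in H_J^+$ such that $[T]\cdot a\le\int h\,d\nu$ for all $a\in\mathcal A$.*

***Proof of Lemma 2.3***: For the first bullet, separate the affine space of closed forms in $a$ from the open convex cone of 2-forms that are positive on $\mathcal L$. The separating functional annihilates exact forms and anti-invariant forms, since these translations preserve the respective sets.

The second bullet is clear if $h=0$. Otherwise, choose smooth $p_j=\frac12F+p_j^-$ with $|p_j^-|^2\le\frac12$ that converge to $p$ almost everywhere for $\mu$. For $t>0$, the form
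$$(1+t)\,h\,q(p_j+tF)^{-1/2}*(p_j+tF)$$
lies in $\mathcal U_h$. As $j\to\infty$, the value of $P$ on it converges to a number that is at most $(1+t)\int h\,q(p+tF)^{1/2}d\mu$. Now let $t\to0$.

For the third bullet, separate $\mathcal U_h$ from the convex set of closed invariant forms with class in $\mathcal A$. This gives a functional $P\ne0$ on invariant forms whose supremum on the latter set is at most $\inf_{\mathcal U_h}P$. It is positive and annihilates exact invariant forms. Extend it by zero on anti-invariant forms.

By Hodge theory, every self-dual form is the self-dual part of an exact form plus a harmonic form. So the map $\Pi d$ from 1-forms to anti-invariant forms has an image of finite codimension. By the open mapping theorem, this image is closed and $\Pi d$ is open onto it. Hence $Q(\Pi d\gamma)=-P(d\gamma)$ defines a continuous functional on the image. Extend it to an anti-invariant current $Q$. Then $T=P+Q$ is closed. Adding a closed anti-invariant form to $Q$ arranges $[T]\in H_J^+$. The second bullet now gives the inequality. ∎

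## 3. Proofs of the theorems

**a) Proof of Theorem 3**

Let $T_1$ be a taming current, with $P_1\ge\varepsilon F$. Suppose that there is no compatible symplectic form. Lemma 2.3 with $h=0$ and $\mathcal A=H_J^+$ gives $T\in\mathcal T$ with $P\ne0$ and $[T]=0$. Proposition 2.2 gives $0=[T^0]\cdot[T]\ge\|Q\|^2$, so $Q=0$. It then gives $0=[T_1^0]\cdot[T]\ge\varepsilon\mu(X)>0$, a contradiction.

Next suppose that $a=[T_1]$ pairs positively with every negative curve. If $e_C\cdot e_C\ge0$, then $C$ pairs non-negatively with every curve, so
$$a\cdot e_C\ge[T_1^0]\cdot e_C\ge\varepsilon\,\mathrm{area}(C)>0.$$
Thus $a$ pairs positively with all curves.

Let $T\in\mathcal T$ have $P\ne0$, and assume that $Q=0$ or $Q_1=0$. Then $a\cdot[T^0]\ge\varepsilon\mu^0(X)$, and so $a\cdot[T]>0$. By Lemma 2.3, $a\in\mathcal K^t$, and $a\in\mathcal K^c$ if $Q_1=0$. For the converse, use $\Phi_\Omega$ with $\Omega$ a taming or compatible form in the class. ∎

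**b) Proof of Theorem 1**

By Theorem 3, there is a class $a_0\in\mathcal K^c$. The proof has three parts.

*Part 1*: The wedge product of a compatible form with a taming form is positive. So $a\cdot b\geq0$ for $a\in\overline{\mathcal K^c}$ and $b\in\overline{\mathcal K^t}$. The cones are open in $H_J^+$ and $H^2(X;\mathbb R)$ respectively, and the cup product is non-degenerate on both spaces. Hence the conditions in the first two bullets are necessary.

*Part 2*: Let $T\in\mathcal T$ have $P\ne0$ and $[T]\in H_J^+$. Then $[T]\ne0$, since $[T]\cdot a_0>0$. Write
$$[T]=b+\sum_{C_i\text{ negative}}\theta_ie_{C_i},\qquad b=[T^0]+\sum_{C_i\text{ not negative}}\theta_ie_{C_i}\in H_J^+ .\tag{3.1}$$
A curve that is not negative pairs non-negatively with every $T'\in\mathcal T$, by Proposition 2.1 and (2.2). Together with Proposition 2.2, this gives $b\cdot[T']\ge0$ whenever $Q=0$ or $Q'=0$. By Lemma 2.3, $b+ta_0$ is in $\mathcal K^t$ for all $t>0$, and it is in $\mathcal K^c$ if $Q=0$. Therefore $b\in\overline{\mathcal K^t}\cap H_J^+$, and $b\in\overline{\mathcal K^c}$ if $Q=0$.

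By (3.1), a class $a$ that obeys the conditions of the first bullet pairs positively with every such $T$. A class that obeys those of the second bullet pairs positively with every such $T$ having $Q=0$. Lemma 2.3 now proves that the conditions are sufficient.

*Part 3*: Write $\sigma=h^2d\mathrm{vol}$ and $V=\int_X\sigma$. Let $\mathcal K_\sigma\subset\mathcal K^c$ be the non-empty convex set of classes of closed forms in $\mathcal U_h$. Let $V_*\ge V$ be the infimum of $a\cdot a$ on $\mathcal K_\sigma$. The third bullet says that $V_*=V$.

The function $a\mapsto a\cdot a_0$ is non-negative on $\overline{\mathcal K^c}$. It is also proper there, because the same is true of the sign when $a_0$ is replaced by any nearby class in $H_J^+$. So for $t>0$, the function $a\cdot a+2t\,a\cdot a_0$ has a minimum on $\overline{\mathcal K_\sigma}$ at some $a_t$. The minimum value tends to $V_*$ as $t\to0$, while $a_t\cdot a_t\ge V_*$. Hence $t\,a_t\cdot a_0\to0$.

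Put $b=a_t+ta_0\in\mathcal K^c$. Minimality gives $b\cdot a\ge b\cdot a_t$ for all $a\in\mathcal K_\sigma$. Apply Lemma 2.3 to the half space $\mathcal A=\{a\in H_J^+:b\cdot a<b\cdot a_t\}$. The resulting class $[T]$ is non-zero and is bounded above on $\mathcal A$, so it is a positive multiple of $b$. Rescale $T$ so that $[T]=b$. Then $b\cdot a_t\le\int h\,d\nu\le V^{1/2}\|\nu\|$.

Since $b$ pairs positively with curves, (2.2) gives $\|\nu\|^2\le[T^0]\cdot b\le b\cdot b$. Thus
$$(b\cdot a_t)^2\le V\,(b\cdot a_t+t\,b\cdot a_0).$$
Divide by $b\cdot a_t\ge V_*\ge V$ to get $V_*\le V+t\,b\cdot a_0$. The last term tends to zero with $t$. ∎

**c) Proof of Theorem 2**

Assume that $h^-=b^{2+}-1$, and define $h$ and $V$ as above. The three conditions are clearly necessary. Suppose that $a$ obeys them.

The cup product on $H_J^+$ has exactly one positive direction. The convex set $\mathcal K^t\cap H_J^+$ consists of classes of positive square, so it lies in one component $\mathcal P$ of the set of such classes. It contains the $H^+_J$ part of $[\omega]$, and therefore $a\in\mathcal P$. A class in $\mathcal P$ pairs positively with every non-zero class in $\overline{\mathcal P}$. Theorem 1 thus gives $a\in\mathcal K^c$.

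Suppose that $a$ contains no form from $\mathcal U_h$. Take $T$ from Lemma 2.3 with $\mathcal A=\{a\}$, and put $b=[T^0]\in H_J^+$. By (2.2),
$$0\le a\cdot b\le a\cdot[T]\le V^{1/2}(b\cdot b)^{1/2}.$$
Since $a\cdot[T]>0$, it follows that $b\cdot b>0$. The reverse Cauchy–Schwarz inequality $(a\cdot b)^2\ge(a\cdot a)(b\cdot b)$ now gives $a\cdot a\le V$, a contradiction.

Assume instead that $h^-<b^{2+}-1$, and let $a\in\mathcal K^c$. Then $H_J^+$ contains a class of positive square orthogonal to $a$. Adding a small multiple of it to $a$ gives $b\in\mathcal K^c$ with $b\cdot b>a\cdot a=a\cdot b$. Let $\beta$ be a compatible form in $b$, and put
$$\sigma=\Big(\frac{a\cdot a}{b\cdot b}\Big)^2\beta\wedge\beta .$$
Then $\int_X\sigma<a\cdot a$. If a compatible $\Omega$ in $a$ obeyed $\Omega\wedge\Omega>\sigma$, then (2.1) would give $a\cdot b=\int_X\Omega\wedge\beta>a\cdot a$, which is false. ∎

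## 4. Smoothing and mass bounds

Fix $T,T'\in\mathcal T$. Choose an integer $m\ge2$ so that $P,Q,P',Q'$ lie in the Sobolev space $H^{-2m}$. Let $\Delta$ be the Hodge Laplacian and put
$$S_r=(1+r^2\Delta)^{-m},\qquad 0<r\le r_0,$$
where $r_0$ is small compared with the injectivity radius. The operator $S_r$ commutes with $*$, $d$ and $d^*$, and it fixes harmonic forms. The Hodge decomposition therefore gives
$$[T]\cdot[T']=(S_rT,*S_rT').\tag{4.1}$$

For $x,y\in X$, write $\rho=\mathrm{dist}(x,y)$ and $w_r=r^{-2}(1+\rho/r)^{-6}$. When $\rho$ is small, let $\tau$ be parallel transport from $y$ to $x$ along the short geodesic. For $(x,\ell),(y,\ell')\in\mathcal L$, put $\delta=|\ell-\tau\ell'|$.

**a) A formula for the intersection number**

**Lemma 4.1**: *On functions and on 2-forms, $S_r^2$ has a continuous kernel $k_r\tau+O(w_r)$. The function $k_r\ge0$ is the same in both cases. It is supported near the diagonal, it obeys $(r^2+\rho^2)k_r\le cw_r$, and $k_r\ge c^{-1}r^{-4}$ where $\rho\le r$.*

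***Proof of Lemma 4.1***: Let $\chi$ be a cutoff function equal to 1 near 0. For $t\le1$, the heat kernel expansion [BGV, Theorems 2.26 and 2.30] shows that the kernel of $e^{-t\Delta}$ is
$$\chi(\rho)(4\pi t)^{-2}e^{-\rho^2/4t}\,\tau+O\big(t^{-1}(1+\rho^2/t)^{-3}\big).$$
For $t\ge1$ the kernel is bounded. Insert this in
$$S_r^2=\frac1{(2m-1)!}\int_0^\infty s^{2m-1}e^{-s}e^{-sr^2\Delta}\,ds,$$
and let $k_r$ be the integral of the leading term. The upper bounds follow from $1+\rho^2/r^2\le(1+s)(1+\rho^2/(sr^2))$. The range $s\ge r^{-2}$ contributes $O(r^4)\le cw_r$. The lower bound comes from the range $1\le s\le2$. ∎

Define
$$A_r(\lambda,\lambda')=\tfrac12\iint k_r\delta^2\,d\lambda\,d\lambda',\qquad E_r(\mu,\mu')=\iint w_r\,d\mu\,d\mu'.$$

**Lemma 4.2**: *The following hold:*
$$[T]\cdot[T']=A_r(\lambda,\lambda')+(S_rQ,S_rQ')+(S_rP,S_rQ')+(S_rQ,S_rP')+O(E_r(\mu,\mu')),\tag{4.2}$$
$$|(S_rP,S_r\beta)|\le c\,E_r(\mu,\mu)^{1/2}\,\|S_r\beta\|\quad\text{for all anti-invariant }\beta\in H^{-2m}.\tag{4.3}$$

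***Proof of Lemma 4.2***: Splitting into self-dual and anti-self-dual parts gives
$$\langle\ell,*\tau\ell'\rangle=\tfrac12\delta^2-\tfrac14|F_x-\tau F_y|^2=\tfrac12\delta^2+O(\rho^2).$$
By Lemma 4.1, $(S_rP,*S_rP')=A_r+O(E_r)$. Since $Q$ and $Q'$ are self-dual, (4.2) follows from (4.1).

For (4.3), let $D=[S_r^{-1},\Pi]=\sum_{j=1}^m\binom mj r^{2j}[\Delta^j,\Pi]$. The commutator $[\Delta^j,\Pi]$ has order at most $2j-1$, because $\Delta$ has scalar symbol. The norm of $S_r$ as a map from $L^2$ to $H^i$ is at most $cr^{-i}$ for $0\le i\le2m$. Hence $DS_r$ has norm at most $cr$ on $L^2$. Taking adjoints, so does $S_rD$.

Put $U=S_rP$. Since $\Pi P=0$, one has $\Pi U=S_rDU$, and thus $S_r^{-1}\Pi S_rU=(DS_r+S_rD)U$. Therefore
$$|(U,S_r\beta)|=|(S_r^{-1}\Pi S_rU,\,S_r\beta)|\le cr\|U\|\,\|S_r\beta\|.$$
Finally, $r^2\|U\|^2\le cE_r(\mu,\mu)$ by Lemma 4.1. ∎

**b) Quadratic growth**

Let $M(r)$ be the supremum of $s^{-2}\mu(B_s(x))$ over $x\in X$ and $s\ge r$. It is finite for each $r>0$. Summing over dyadic shells gives
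$$\int w_r(x,y)\,d\mu(y)\le c\sum_{j\ge0}2^{-4j}\,(2^jr)^{-2}\mu(B_{2^jr}(x))\le cM(r).\tag{4.4}$$
So $E_r(\mu,\mu)\le cM(r)$. Lemma 4.2 with $T'=T$ then gives
$$A_r(\lambda,\lambda)+\|S_rQ\|^2\le c\,(1+M(r)).\tag{4.5}$$

**Proposition 4.3**: *If $T\in\mathcal T$, then*
$$\mu(B_r(x))\le cr^2,\qquad Q\in L^2,\qquad \iint_{\rho<r}\delta^2\,d\lambda\,d\lambda\le cr^4.\tag{4.6}$$

***Proof of Proposition 4.3***: By (4.5) and Lemma 4.1, it is enough to bound $M$. Take normal coordinates $z$ at $x$. Let $J_0$ and $F_0$ be the constant extensions of $J$ and $F$ from $x$, and let $\eta=\frac12F_0(z,\cdot)$, so that $d\eta=F_0$. Let $\chi$ be a cutoff function supported in $B_{r_0/2}(x)$ and equal to 1 on $B_{r_0/4}(x)$. For $r\le r_0/4$, consider the exact form $\alpha=d\big(\chi\,(|z|^2+r^2)^{-1}\eta\big)$. Where $\chi=1$,
$$\alpha=\frac{F_0}{|z|^2+r^2}-\frac{z\wedge J_0z}{(|z|^2+r^2)^2}.$$
This form is $J_0$-invariant, and its value on a unit $J_0$-complex line is at least $r^2(|z|^2+r^2)^{-2}$. Since $J-J_0=O(|z|)$,
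$$\alpha(\ell)\ge\frac{1_{B_r(x)}}{4r^2}-\frac c{|z|+r},\qquad|\nabla^j\Pi\alpha|\le\frac{c_j}{(|z|+r)^{1+j}}.$$

Use a dyadic partition of unity to write $\Pi\alpha=\sum_s\beta_s$, where $s=2^ir\le r_0$ with $i\geq0$. Each $\beta_s$ is supported in $B_{2s}(x)$ and obeys $|\nabla^j\beta_s|\le c_js^{-1-j}$. Then $\|S_s^{-1}\beta_s\|\le cs$, so (4.5) gives
$$|Q(\alpha)|\le c\sum\nolimits_ss\,\|S_sQ\|\le c\,(1+M(r))^{1/2}.$$

Fix $R\le r_0/4$ and suppose that $r\le R$. Summing over dyadic shells inside $B_R(x)$ bounds $\int(|z|+r)^{-1}d\mu$ by $cRM(r)+cR^{-1}$. Now $P(\alpha)=-Q(\alpha)$, so
$$r^{-2}\mu(B_r(x))\le cRM(r)+cR^{-1}+c\,(1+M(r))^{1/2}.$$
Apply this to all radii between $r$ and $R$, and bound the larger balls by the total mass. The result is
$$M(r)\le cRM(r)+cR^{-2}+c\,(1+M(r))^{1/2},$$
with $c$ independent of $R$. Choosing $R$ with $cR<\frac12$ bounds $M(r)$ independently of $r$. ∎

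## 5. The curves in a current

This section proves Proposition 2.1. It uses the following known results, in which $\mathcal H^2$ is Hausdorff measure.

- *Densities* [Si, §3]. A measure with $\mu(B_r(x))\le cr^2$ for all balls vanishes on $\mathcal H^2$-null sets. If a finite measure $\mu$ vanishes on a Borel set $Y$, then $r^{-2}\mu(B_r(x))\to0$ for $\mathcal H^2$-almost every $x\in Y$.
- *Rectifiability* [Si, Theorem 32.1]. Suppose that a closed 2-dimensional current has finite mass, and that its mass measure has positive upper 2-density almost everywhere for that measure. Then the current is integration over an oriented, countably rectifiable set with a positive real multiplicity.
- *Regularity* [RT, Theorem I.1]. A closed, integer rectifiable current in $X$ whose oriented tangent planes are almost everywhere $J$-complex lines is a finite sum of currents $\Phi_C$. The hypothesis in [RT] that $J$ locally has a compatible symplectic form always holds in dimension 4 [Le].

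**a) The density**

Fix a smooth, non-increasing function $\phi\ge0$ on $[0,\infty)$. Require that it be positive on $[0,\frac14]$, vanish on $[1,\infty)$, and obey $\int_{\mathbb R^2}\phi(|z|^2)=1$. Below, $\phi$ and $\phi'$ are evaluated at $\rho^2/r^2$. Define a smooth, uniformly bounded function by
$$\theta_r(x)=r^{-2}\int\phi\,d\mu(y).$$
Given $x$ and a nearby $(y,\ell')$, let $z\in T_xX$ be the normal coordinate of $y$. Let $z^\perp$ be the component of $z$ orthogonal to the plane $\tau\ell'$. Set
$$N_r(x)=r^{-4}\int|\phi'|\,|z^\perp|^2\,d\lambda(y,\ell').$$

**Lemma 5.1**: *The limit $\theta=\lim_{r\to0}\theta_r$ exists at every point, and it vanishes almost everywhere for $d\mathrm{vol}$. There is a sequence $r_i\to0$ with $\int N_{r_i}\,d\mu\to0$.*

***Proof of Lemma 5.1***: The current $T$ annihilates $d(\phi\eta)=\phi F_0+r^{-2}\phi'\,z\wedge J_0z$. This form is $J_0$-invariant, bounded, and supported in $B_r(x)$. Its anti-invariant part is thus $O(r)$, so the value of $Q$ on it is at most $cr\int_{B_r(x)}|Q|\le cr^3$. Its value on $\ell'$ is $\phi+r^{-2}\phi'(|z|^2-|z^\perp|^2)+O(r)$. Using (4.6),
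$$r\,\partial_r\theta_r=-2r^{-2}\int(\phi+r^{-2}|z|^2\phi')\,d\mu=2N_r+O(r).$$
Hence $\theta_r+cr$ is non-decreasing in $r$, and $\int_0^{r_0}N_r(x)\,\frac{dr}r\le c$. The first fact gives the limit. The second, integrated against $\mu$, gives the sequence. Finally, $\int\theta_r\,d\mathrm{vol}\le cr^2$, so $\theta$ vanishes almost everywhere by Fatou's lemma. ∎

Note that $\theta(x)=0$ if and only if $r^{-2}\mu(B_r(x))\to0$.

**b) Functions of the density**

**Proposition 5.2**: *If $f$ is a smooth function with $f(0)=0$, then the current $f(\theta)P$ is closed.*

***Proof of Proposition 5.2***: The proof has three steps.

*Step 1*: Let $\ell=v\wedge Jv$ be at $x$. For any $z\in T_xX$,
$$\big|\langle z,v\rangle-\langle z\wedge Jv,\tau\ell'\rangle\big|\le c\,\big(\delta|z^\perp|+\delta^2|z|\big).\tag{5.1}$$
To see this, note that a unit vector in either of the two planes is within $c\delta$ of the other plane. So $|\langle z^\perp,v\rangle|\le c\delta|z^\perp|$, while $\langle z^\perp\wedge Jv,\tau\ell'\rangle=0$. It remains to treat $z$ in the plane $\tau\ell'$. Its component $n$ orthogonal to $\ell$ obeys $|n|\le c\delta|z|$, and
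$$\langle z\wedge Jv,\tau\ell'\rangle=\langle z,v\rangle\,(1-\tfrac12\delta^2)+\langle n\wedge Jv,\tau\ell'-\ell\rangle.$$
This proves (5.1).

*Step 2*: The derivative of $\theta_r$ at $x$ is $d\theta_r(v)=-2r^{-4}\int\phi'\langle z,v\rangle\,d\mu$. View $Jv$ as a constant 1-form in the normal coordinates. Then $T$ annihilates $d(\phi\,Jv)=2r^{-2}\phi'\,z\wedge Jv$. In normal coordinates, $\ell'$ differs from $\tau\ell'$ by $O(|z|^2)$. Hence
$$\Big|\int\phi'\,\langle z\wedge Jv,\tau\ell'\rangle\,d\lambda\Big|\le cr\int_{B_r(x)}|Q|\,d\mathrm{vol}+cr^5.$$

Let $|d\theta_r|_\ell$ be the norm of the restriction of $d\theta_r$ to the plane $\ell$. By (5.1),
$$|d\theta_r|_\ell\le cr^{-4}\int_{\rho<r}\big(|\phi'|\,\delta|z^\perp|+r\delta^2\big)\,d\lambda(y,\ell')+cr^{-3}\int_{B_r(x)}|Q|\,d\mathrm{vol}+cr.$$
Integrate this in $(x,\ell)$, and use the Cauchy–Schwarz inequality and the last bound in (4.6). With $G_r(y)=r^{-3}\mu(B_r(y))$, the result is
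$$\int|d\theta_r|_\ell\,d\lambda\le c\Big(\int N_r\,d\mu\Big)^{1/2}+c\,(|Q|,G_r)+cr.\tag{5.2}$$

*Step 3*: The function $G_r$ obeys $G_r\le cr^{-1}$ and $\int G_r\,d\mathrm{vol}\le cr$. So it is bounded in $L^2$ and tends to zero in $L^1$. It therefore tends weakly to zero in $L^2$, and $(|Q|,G_r)\to0$. Note also that $|d\theta_r|\le cG_r$.

For any smooth 1-form $\gamma$, the fact that $T$ is closed gives
$$T\big(f(\theta_r)\,d\gamma\big)=-T\big(f'(\theta_r)\,d\theta_r\wedge\gamma\big).$$
Along the sequence $r_i$, the right side tends to zero: use (5.2) for $P$, and the bound $|d\theta_r|\le cG_r$ for $Q$. By dominated convergence and Lemma 5.1, the left side tends to $(f(\theta)P)(d\gamma)$. ∎

**c) Proof of Proposition 2.1**

The assertion $Q\in L^2$ is part of (4.6). Fix $n\in\mathbb Z$ and let $Y=\{2^n\le\theta<2^{n+1}\}$. Taking bounded pointwise limits of the functions $f$ in Proposition 5.2 shows that both $1_YP$ and $\theta^{-1}1_YP$ are closed.

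By the density facts, the measure $1_{X\setminus Y}\,\mu$ has density zero at $\mathcal H^2$-almost every point of $Y$. So $1_Y\mu$ has density $\theta>0$ at $\mathcal H^2$-almost every point of $Y$, and hence at $\mu$-almost every point of $Y$. The mass measure of $1_YP$ is comparable to $1_Y\mu$, so the rectifiability theorem applies to $1_YP$.

The orienting bivector of this rectifiable current is a positive multiple of $p$. Thus $p$ is decomposable there, which means that it is a unit complex line. It follows that $1_Y\mu$ is the multiplicity times $\mathcal H^2$ on the rectifiable set. At almost every point of that set, the density of this measure equals the multiplicity. So the multiplicity is $\theta$.

Consequently $\theta^{-1}1_YP$ is a closed rectifiable current with multiplicity one and complex tangent planes. By the regularity theorem, it is a finite sum $\sum_i\Phi_{C_i}$ over distinct curves. Remove from each $C_i$ its singular points and its intersections with the other curves. What remains is a connected surface. Since $1_YP=\theta\sum_i\Phi_{C_i}$ is closed, $\theta$ has distributional derivative zero on this surface. So $\theta$ equals a constant $\theta_i$ almost everywhere on $C_i$.

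Summing over $n$ gives $1_{\{\theta>0\}}P=\sum_i\theta_i\Phi_{C_i}$, with $\sum_i\theta_i\,\mathrm{area}(C_i)\le\mu(X)$. The remainder $T^0=1_{\{\theta=0\}}P+Q$ is therefore closed, and it is diffuse by its definition. One has $\nu^0=\nu$ because $q(p)=0$ almost everywhere on the curves. A bound $P\ge\varepsilon F$ passes to $P^0$ because $\{\theta>0\}$ has zero volume. ∎

## 6. Intersections with a diffuse current

***Proof of Proposition 2.2***: The proof has three parts.

*Part 1*: Suppose that $T$ is diffuse. Then $\mu$ vanishes on $\{\theta>0\}$, so this set is $\mathcal H^2$-null by the density facts. By (4.6) for $T'$, it is also $\mu'$-null. The left side of (4.4) is bounded, and it tends to zero wherever $\theta(x)=0$. Hence $E_r(\mu,\mu')\to0$. By symmetry, the same holds if $T'$ is the diffuse current.

By (4.3) and (4.6), $|(S_rP,S_r\beta)|\le c\|\beta\|$ for all anti-invariant $\beta\in L^2$. For smooth $\beta$, this pairing equals $P(S_r^2\beta)$, which tends to $P(\beta)=0$. By approximation, $(S_rP,S_rQ')\to0$, and likewise $(S_rQ,S_rP')\to0$. So (4.2) becomes
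$$[T]\cdot[T']=(Q,Q')+\lim_{r\to0}A_r(\lambda,\lambda').\tag{6.1}$$
This holds for any measures $\lambda,\lambda'$ that represent $P,P'$.

*Part 2*: Suppose that $P\ge\varepsilon F$. Choose $\lambda$ to be a measure representing $P-\varepsilon\Phi_F$, plus $2\varepsilon\,d\mathrm{vol}$ times the round probability measure on the fibers of $\mathcal L$. One has
$$\tfrac12\delta^2\ge\tfrac12-\langle\ell^-,\tau\ell'^-\rangle,\tag{6.2}$$
and the round average of the right side over $\ell$ is $\frac12$. Also $\int k_r\,d\mathrm{vol}=1+O(r^2)$, by Lemma 4.1 and the identity $S_r1=1$. Thus $\lim A_r\ge\varepsilon\mu'(X)$, which proves the first bullet.

*Part 3*: Take $T'=T$, with $T$ diffuse. The average of (6.2) over the fibers at $x$ and $y$, with respect to $\lambda$, is at least
$$\tfrac12-|p^-(x)|\,|p^-(y)|\ \ge\ q(p(x))^{1/2}\,q(p(y))^{1/2}.$$
By Lemma 4.1 for functions, and since $\nu\le\mu$,
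$$A_r(\lambda,\lambda)\ge\iint k_r\,d\nu\,d\nu=\|S_r\nu\|^2+O(E_r(\mu,\mu)).$$
So (6.1) gives $\limsup\|S_r\nu\|^2\le[T]\cdot[T]$. Since $S_r\nu\to\nu$ as distributions, the second bullet follows. ∎

## 7. Consequences and examples

**a) Weak solutions of the Calabi–Yau equation**

**Proposition 7.1**: *Suppose that $J$ is tamed and $h^-=b^{2+}-1$. Let $a\in\mathcal K^c$, and let $\sigma$ be a volume form with $\int_X\sigma=a\cdot a$. Then $a$ contains a diffuse $T\in\mathcal T$ with $Q=0$ whose absolutely continuous part $\Phi_\Omega$ obeys $\Omega\wedge\Omega=\sigma$ almost everywhere.*

***Proof of Proposition 7.1***: Write $\sigma=h^2d\mathrm{vol}$. Theorem 2 gives compatible forms $\Omega_j$ in $a$ with $\Omega_j\wedge\Omega_j>(1-\frac1j)\sigma$. Their masses are bounded, because their integrals against a fixed compatible form are constant. Let $T$ be a weak limit of a subsequence.

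For smooth $f>0$ and $\beta\in\mathcal U_f$, (2.1) gives $T(\beta)\ge\int fh\,d\mathrm{vol}$. The second bullet of Lemma 2.3 then gives $\nu\ge h\,d\mathrm{vol}$. By (2.2),
$$a\cdot a=\|h\|^2\le\|\nu\|^2\le[T^0]\cdot a=a\cdot a-\sum\nolimits_i\theta_i\,a\cdot e_{C_i}.$$
So no curves occur, and $\nu=h\,d\mathrm{vol}$. The latter identity gives the asserted equation. ∎

**b) Kleiman's criterion and inflation**

Suppose that $b^{2+}=1$ and that $\omega$ tames $J$. Let $\mathcal C$ be the closed convex cone generated by the classes of curves. By [T1, Proposition 2.1] and [T2, Proposition 1.1], every integral class in the cone $\mathcal P$ of Section 3c has a multiple that is a sum of classes of curves. So $\overline{\mathcal P}\subset\mathcal C$, and a class that is positive on $\mathcal C\setminus\{0\}$ lies in $\mathcal P$. Theorem 2 and the openness of the cones now give
$$\mathcal K^c=\mathcal K^t=\{a:\ a\cdot b>0\text{ for all }b\in\mathcal C\setminus\{0\}\}.$$
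Together with Theorem 2, this answers the $b^{2+}=1$ part of [Z, Question 1.4].

Now let $b^{2+}$ be arbitrary. Let $\Omega$ be a compatible form, let $C$ be any curve, and let $t\ge0$ obey $([\Omega]+te_C)\cdot e_C>0$. Theorem 3, applied to $\Phi_\Omega+t\Phi_C$, shows that $[\Omega]+te_C$ contains a form compatible with the same $J$. The same holds for taming forms. For taming forms and embedded $C$, this is the inflation lemma of McDuff and Buse; see [CPP].

**c) Two structures on the 4-torus**

Let $\omega_1,\omega_2,\omega_3$ be the standard constant self-dual forms on $\mathbb R^4/\mathbb Z^4$, with associated complex structures $J_1,J_2,J_3$.

The first example shows that the condition on $b$ in the first bullet of Theorem 1 cannot be replaced by a condition on $a\cdot a$. (The revised version of [O] also has a 4-torus example that separates the two cones.) Let $J$ be the orthogonal structure with $F=\sum f_i\omega_i$. Here $f$ is a map to $S^2$ whose image spans $\mathbb R^3$ and which obeys $f_1>2|f_2|$.

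A closed anti-invariant form is harmonic, hence constant. Being orthogonal to $F$ everywhere, it is zero. So $h^-=0$. Both $\omega_1+2\omega_2$ and $\omega_1-2\omega_2$ tame $J$, and their cup product is negative, so neither class is in $\mathcal K^c$. Thus $\mathcal K^c$ is a proper subset of the connected set $\mathcal K^t$, all of whose classes have positive square and are positive on curves. The $b^{2+}>1$ part of [Z, Question 1.4] therefore has a negative answer.

In the second example, curves do determine the cones although $h^-<b^{2+}-1$. Translate the six coordinate 2-tori so that only complementary ones meet. The three complementary pairs are then disjoint from each other, and the $i$-th pair is $J_i$-holomorphic. The form $\omega=\omega_1+\omega_2+\omega_3$ tames each $J_i$. The space of $\omega$-tame structures at a point is contractible, so some $\omega$-tame $J$ equals $J_i$ near the $i$-th pair.

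The six classes form a basis of $H^2$ whose intersection matrix is a sum of three hyperbolic planes. A taming class pairs positively with all six, so it lies in the open orthant that they span. Each of the six has square zero, so it lies in $\overline{\mathcal K^c}$ by Part 2 of the proof of Theorem 1. Hence $h^-=0$, and both $\mathcal K^c$ and $\mathcal K^t$ equal this orthant.
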